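\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\partial}
\newcommand{\Sg}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\mBY}{\mathbf{m}_{\mathrm{BY}}}
\newcommand{\FH}{\mathring{H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\inte}{int}

\title[Stability of the quasi-local PMT]{Stability of the quasi-local positive mass theorem without a graphical hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
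\subjclass[2020]{53C20, 53C23, 83C99}

\begin{document}

\begin{abstract}
We prove that the rigidity statement for the Brown--York mass is stable in every dimension $n\geq3$. A compact manifold with non-negative scalar curvature, mean convex boundary isometric to that of a strictly convex domain $U\subset\R^n$, and small Brown--York mass $m$ becomes close to $U$ once it is cut along a hypersurface of area $O(m^{\frac{n-1}{n-2}})$. Closeness holds in the measured Gromov--Hausdorff and intrinsic flat senses, and the exponent is optimal. For $n=3$ the area is at most $(16\pi+o(1))m^2$, and the constant is optimal too. The same bounds hold for the ADM mass, which proves a conjecture of Ilmanen up to a factor $1+o(1)$.

For graphs in $\R^{n+1}$ we also obtain the optimal rate of flat convergence, without assuming that level sets are outer-minimizing.
\end{abstract}

\maketitle

\section{Introduction}

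By the positive mass theorem \cite{SY79,Witten,SY17,BW}, a complete asymptotically flat manifold with non-negative scalar curvature has non-negative ADM mass, and only Euclidean space has mass zero. Small mass does not make the whole manifold close to Euclidean space. It can contain deep wells of large volume \cite{LeeSormani}, as well as thin ``drawstrings'' that shorten distances \cite{KX}. Stability theorems therefore either restrict the class of manifolds or discard part of each manifold.

Theorems of the first kind cover rotationally symmetric manifolds \cite{LeeSormani} and graphs in Euclidean space \cite{HL,HLS,HLP}. The second kind was proposed by Huisken and Ilmanen \cite{HI}. Dong and Song \cite{DS} proved that asymptotically flat $3$-manifolds with non-negative scalar curvature and masses $m_i\to0$ converge to $\R^3$ in the pointed measured Gromov--Hausdorff sense after removing sets of boundary area at most $m_i^2/\xi(m_i)$. Here $\xi$ is any prescribed positive continuous function tending to $0$ at $0$. Ilmanen conjectured that area $16\pi m_i^2$ is enough \cite[Conjecture 1.2]{DS}. Wang and Zhang \cite{WZ} recently extended the convergence to all dimensions, obtaining metric distortion $C\sqrt{\epsilon}$ at the cost of area $C(m/\epsilon)^{\frac{n-1}{n-2}}$. In both works, convergence comes with an area bound that exceeds the area
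\[
A(m):=\omega_{n-1}(2m)^{\frac{n-1}{n-2}}
\]
of the Schwarzschild horizon by an unbounded factor.

This article concerns the quasi-local problem. Shi and Tam \cite{ST} proved positivity and rigidity for the Brown--York mass $\mBY$, and the stability of their theorem was raised in \cite[Problem 7.3]{Sormani}. Alaee, Cabrera Pacheco and McCormick \cite{ACM} proved stability in the Federer--Fleming flat distance for graphs in $\R^{n+1}$ of controlled height whose level sets are strictly mean convex and outer-minimizing.

We remove the graphical hypothesis. For a smooth, bounded, strictly convex domain $U\subset\R^n$, let $\mathcal F_U$ be the class of compact manifolds with non-negative scalar curvature that have one strictly mean convex boundary component $\Sg$ isometric to $\pr U$, all other boundary components being minimal (Definition \ref{def-family}). The following is a simplified form of our main result, Theorem \ref{thm-main2}.

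\begin{thm}\label{thm-main}
Let $n\geq3$ and let $(\Omega_i,g_i)\in\mathcal F_U$ satisfy $0<m_i:=\mBY(\Sg_i)\to0$. There are connected compact domains $E_i\subset\Omega_i$ which, with their own length metrics, converge to $\overline U$ in the measured Gromov--Hausdorff and intrinsic flat senses. Moreover $\vol(E_i)\to\vol(U)$, $|\Sg_i\setminus E_i|\to0$, and
\begin{equation}\label{eq-main}
|\pr E_i\setminus\Sg_i|\leq(\Lambda_n+o(1))\,A(m_i),
\end{equation}
where $\Lambda_n$ depends only on $n$, and $\Lambda_3=1$.
\end{thm}

Nothing is assumed about diameter or volume, and no uniform bound is placed on the mean curvature. The cut cannot be avoided, and \eqref{eq-main} is false with any constant smaller than $1$ (Remark \ref{rem-sharp}). The proof also improves the area bounds of \cite{DS,WZ}.

\begin{thm}\label{thm-AF}
Let $(M_i,g_i)$ be complete, connected, oriented, asymptotically flat $n$-manifolds, $n\geq3$, with non-negative scalar curvature and a distinguished end of ADM mass $0<m_i\to0$. There are connected domains $E_i$ containing that end, with compact boundary of area at most $(\Lambda_n+o(1))A(m_i)$, which with their own length metrics converge to $\R^n$ in the pointed measured Gromov--Hausdorff sense for every choice of base points. In particular, $|\pr E_i|\leq(16\pi+o(1))m_i^2$ if $n=3$.
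\end{thm}

We do not remove the term $o(1)$, so Ilmanen's inequality is proved only asymptotically. We also do not determine the best constant for $n\geq4$.

For graphs we strengthen the main theorem of \cite{ACM} directly, with no cut. The class $\mathcal G_U$ below (Definition \ref{def-graphs}) contains the graphs treated there. It involves no outer-minimizing or strict mean convexity condition, and $U$ need not be convex.

\begin{thm}\label{thm-graphs}
Let $f\in\mathcal G_U$ have Brown--York mass $m$, and put $L=\max f-\min f$. Then, with $C=C(U)$,
\begin{align*}
d_F\big(\graph[f],\overline U\times\{0\}\big)&\leq C\big(m^{1/2}+Lm^{\frac n{n-2}}\big),\\
\big|\vol(\graph[f])-\vol(U)\big|&\leq C\big(m^{1/2}+Lm^{\frac{n-1}{n-2}}\big).
\end{align*}
If $\pr U$ is strictly mean convex, $m^{1/2}$ can be replaced by $m$ in the second line.
\end{thm}

The rate $m^{1/2}$ for the flat distance is optimal. The rate in \cite{ACM} for $n\geq4$ is $m^{\frac1{n-2}}|\log m|$. Apart from \cite{ACM} and its analogue for hyperbolic graphs \cite{AL}, we know of no earlier stability theorem for the Brown--York mass.

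Our starting point is the energy estimate for almost isometric coordinates used by Dong and Song, which rests on \cite{BKKS}, and by Wang and Zhang. For $n\geq4$ we therefore rely on the preprint \cite{WZ}, and on the positive mass theorem in all dimensions. From there we treat wells and shortcuts separately. In dimension three the wells are cut along a $\mu$-bubble in the sense of Gromov \cite{Gromov}. Its minimizing property yields a trace inequality, which lets us make it trapped by a conformal change of negligible mass, and the Penrose inequality then bounds its area. In all dimensions, the shortcuts are removed at the cost of area $o(A(m))$. Finally we locate $\Sg$ in the coordinates, although the Shi--Tam extension need not be uniformly close to the Euclidean metric.

Section \ref{Sdefs} contains the definitions and the results we quote. Section \ref{Sest} establishes the area and volume estimates. Theorems \ref{thm-main} and \ref{thm-AF} are proved in Section \ref{Sproof}, and Theorem \ref{thm-graphs} in Section \ref{Sgraphs}.

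\section{The Brown--York mass and asymptotically flat extensions}\label{Sdefs}

We write $\vol$ for Riemannian volume, $\Leb$ for Lebesgue measure, $|\cdot|$ for $(n-1)$-dimensional measure and $P$ for perimeter. The Euclidean metric and derivative are $\delta$ and $D$, and $\omega_{n-1}=|\mathbb S^{n-1}|$. The closed domains we construct are finite unions and intersections of smooth ones. Radii and levels are always chosen generically, so that the boundaries are Lipschitz and consist of smooth pieces meeting transversally. The length metric of a domain $E$ is $d_E$. Until Section \ref{Sgraphs}, $U\subset\R^n$ is a fixed bounded convex open set whose boundary is smooth with positive definite second fundamental form.

\begin{definition}\label{def-family}
A compact, connected, orientable $n$-manifold $(\Omega,g)$ belongs to $\mathcal F_U$ if $R_g\geq0$ and $\pr\Omega=\Sg\sqcup\Sg_H$, where
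\begin{enumerate}[(i)]
\item $\Sg$ is identified isometrically with $\pr U$ and has outward mean curvature $H>0$, and
\item $\Sg_H$ is minimal, and possibly empty or disconnected.
\end{enumerate}
With $H_o$ the mean curvature of $\pr U$ in $\R^n$, the Brown--York mass is
\[
\mBY(\Sg)=\frac1{(n-1)\omega_{n-1}}\int_\Sg(H_o-H).
\]
\end{definition}

Identify $X:=\R^n\setminus U$ with $\Sg\times[0,\infty)$ by means of the nearest point projection $\pi:X\to\Sg$ and the distance $r$ to $U$, so that $\delta=dr^2+g_r$. The level set $\Sg_r$ has Euclidean mean curvature $H_r>0$ and scalar curvature $R_r>0$.

\begin{thm}[{\cite[Theorem 2.1 and Lemma 4.2]{ST}}]\label{thm-ST}
The problem
\[
H_r\,\pr_ru=u^2\Delta_{g_r}u+\tfrac12R_r(u-u^3),\qquad u|_{r=0}=H_o/H,
\]
has a positive solution on $X$. The metric $u^2dr^2+g_r$ is scalar flat and asymptotically flat, and induces the mean curvature $H$ on $\Sg$. The function $\mu(r)=\int_{\Sg_r}H_r(1-u^{-1})$ satisfies
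\[
\mu'(r)=-\tfrac12\int_{\Sg_r}R_r(u+u^{-1}-2),
\]
and $\mu(r)/((n-1)\omega_{n-1})$ tends to the ADM mass as $r\to\infty$.
\end{thm}

We call $M=\Omega\cup X$, with the glued metric $g$, the \emph{Shi--Tam extension} of $\Omega$. Its mass is at most $\mBY(\Sg)$. Since $g_r\geq g_0$, the map $\pi$ is $1$-Lipschitz with respect to $g$.

Consider a complete, connected, oriented manifold $M$ with $R_g\geq0$, compact minimal boundary (possibly empty), and finitely many asymptotically flat ends, one of them distinguished. We call it \emph{regular} if its ends are harmonically flat and its double across $\pr M$ is smooth. We use the following standard fact. Such a metric $g$, either smooth or with a corner across which the mean curvatures agree, admits for each $\eta>0$ a regular metric $\hat g$ with
\begin{equation}\label{eq-approx}
(1-\eta)g\leq\hat g\leq(1+\eta)g,\qquad |m_{\mathrm{ADM}}(\hat g)-m_{\mathrm{ADM}}(g)|\leq\eta.
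\end{equation}
To obtain it one applies Miao's smoothing \cite{Miao} and the density theorem \cite{SY81} equivariantly on the double; see \cite{Bray,MM}. In particular, Shi--Tam extensions have non-negative mass.

\begin{lemma}\label{lem-u}
Let $Q=\{0<r<2\}$ and $m=\mBY(\Sg)$. Then, with $C=C(U)$,
\[
u\leq Cr^{-1/2}\ \text{ on }Q,\qquad\int_Q(u+u^{-1}-2)\,dx\leq Cm.
\]
In particular, $u\to1$ in $L^1(Q)$ as $m\to0$.
\end{lemma}

\begin{proof}
If $c=\inf_QR_r/H_r$, then $(1-e^{-cr})^{-1/2}$ is a supersolution that is infinite at $r=0$. This gives the first bound. The second follows by integrating $\mu'$, since $\mu(\infty)\geq0$. The last statement follows from $(u-1)^2=u(u+u^{-1}-2)$ and the Cauchy--Schwarz inequality.
\end{proof}

Next we recall the results that produce coordinates.

\begin{thm}\label{thm-3d}
Let $n=3$.
\begin{enumerate}[(i)]
\item \cite[Lemma 4.1]{HI} The distinguished end of a regular manifold lies in an exterior region $M_{\rm ext}$, which is diffeomorphic to $\R^3$ minus finitely many balls and has minimal boundary. Its interior is an open subset of $\inte M$.
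\item \cite{BKKS} The harmonic functions $\Phi^1,\Phi^2,\Phi^3$ on $M_{\rm ext}$ with zero Neumann data that are asymptotic to the coordinate functions form an asymptotically flat chart near infinity, and
\[
\int_{M_{\rm ext}}\frac{|\nabla^2\Phi^j|^2}{|\nabla\Phi^j|}\leq16\pi\, m_{\mathrm{ADM}}.
\]
\item \cite{Bray} An outer-minimizing closed minimal surface, possibly disconnected, which bounds an asymptotically flat manifold with one end and $R\geq0$ has area at most $16\pi m_{\mathrm{ADM}}^2$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 3.1, Lemma 3.3 and Section 4]{WZ}}]\label{thm-WZ}
Let $(M,g)$ be regular without boundary. There are $\tau=\tau(n)>0$ and smooth solutions $v_1,\dots,v_n$ of the minimal graph equation on $M$ such that on the distinguished end
\[
v_j=\tau x^j+z_j+O_{3,\alpha}(|x|^{\frac94-n}),\qquad|D^kz_j|\leq C(n,k)\,m_{\mathrm{ADM}}\,|x|^{3-n-k},
\]
while $v_j=O_{3,\alpha}(|x|^{2-n})$ on the other ends. If $W_j=(1+|dv_j|^2)^{1/2}$ and $\bar g_j=g+dv_j^2$, then $\tilde g_j=W_j^{-2/(n-1)}\bar g_j$ has scalar curvature
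\[
\tilde R_j=W_j^{\frac2{n-1}}\Big(R_g+W_j^{-2}|\nabla^2v_j|_{\bar g_j}^2+\tfrac n{n-1}|d\log W_j|_{\bar g_j}^2\Big).
\]
\end{thm}

The next lemma is essentially contained in \cite{DS,WZ}. We include the argument because we allow a boundary, which is handled as in Bray's mass--capacity inequality \cite{Bray}.

\begin{lemma}\label{lem-energy}
Let $(M,g)$ be regular with mass at most $m$. On $M$, or on $M_{\rm ext}$ if $n=3$, there are a smooth map $\Phi$ into $\R^n$ and a locally Lipschitz function $F\geq|\Phi^*\delta-g|_g$ with the following properties. On the distinguished end, $F\to0$ and $\Phi$ is a diffeomorphism between neighborhoods of infinity. The set $M_F=\{F\leq\frac14\}$ avoids the boundary and is the union of such a neighborhood and a compact set. Finally,
\[
\int_{M_F}|\nabla F|^2\leq C(n)\,m.
\]
\end{lemma}

\begin{proof}
For $n=3$, take $\Phi$ from Theorem \ref{thm-3d} and $F=|\Phi^*\delta-g|_g$. The Neumann condition gives $F\geq1$ on the boundary. On $M_F$ we have $|\nabla\Phi^j|\leq2$ and $|\nabla F|\leq C|\nabla^2\Phi|$, so the estimate follows.

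For $n\geq4$, pass to the double if $\pr M\neq\emptyset$, and set $\Phi=\tau^{-1}(v_1,\dots,v_n)$. By the expansions in Theorem \ref{thm-WZ}, after a linear change of coordinates $\tilde g_j$ is asymptotically flat, has mass at most $Cm$, and satisfies $0\leq\tilde R_j=O(|x|^{2-2n})$. Put $V_j=\frac{n-2}{4(n-1)}\tilde R_j$ for $j\geq1$, and put $\tilde g_0=g$, $V_0=0$.

Solve $\Delta_{\tilde g_j}\phi=V_j\phi$ with limit $1$ on the distinguished end and limit $t\in[0,1]$ on the others. For $t>0$ the metric $\phi^{4/(n-2)}\tilde g_j$ is complete with non-negative scalar curvature. The positive mass theorem thus bounds the flux of $\phi$ through the distinguished end by $Cm$. The flux is affine in $t$, so the same bound holds for the solution $\phi_j$ with $t=0$. Integrating by parts,
\[
\int\big(|d\phi_j|_{\tilde g_j}^2+V_j\phi_j^2\big)\,dV_{\tilde g_j}\leq Cm.
\]
Let $F=|\Phi^*\delta-g|_g+\sum_{j=0}^n(1-\phi_j)$ on $M$, and note that $0\leq\phi_j\leq1$. The sum of $\phi_0$ and its reflection is at most $1$, so $F\geq\frac12$ on $\pr M$. The same holds far out on the other ends. On $M_F$ we have $\phi_j\geq\frac34$, and each $\tilde g_j$ is uniformly equivalent to $g$. Hence $\nabla^2v_j$ and $\nabla\phi_j$ have squared $L^2(M_F)$ norms at most $Cm$, and so does $\nabla F$.
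\end{proof}

\section{Area and volume estimates}\label{Sest}

In this section $(M,g)$ runs through a sequence of regular manifolds of mass at most $m$, where $0<m\to0$. We suppress the index, and all statements are for sufficiently small $m$. Set
\[
\ell=m^{\frac1{n-2}},\qquad\eps=|\log m|^{-1},
\]
so that $A(m)$ is a constant multiple of $\ell^{n-1}$. We write $a\lesssim b$ if $a\leq C\eps^{-C}b$ with $C$ independent of the index.

The map $\Phi$ need not be injective on $M_F$. Our first step is to select one sheet and transfer the energy estimate to $\R^n$.

\begin{lemma}\label{lem-sheet}
There are a locally Lipschitz function $q:\R^n\to[0,\frac14]$, tending to $0$ at infinity, and a smooth embedding $\Psi:\{q<\frac14\}\to M_F$ such that
\[
\Phi\circ\Psi=\mathrm{id},\qquad F\circ\Psi\leq q,\qquad\int_{\R^n}|Dq|^2\leq C(n)\,m.
\]
If $K\subset\{q<\frac14\}$ is closed in $\R^n$, then $\Psi(K)$ is closed in $M$ and has boundary $\Psi(\pr K)$.
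\end{lemma}

\begin{proof}
On $M_F$ the map $\Phi$ is proper and $d\Phi$ is invertible. So each point of $\R^n$ has a neighborhood over which all preimages in $M_F$ are given by finitely many smooth local inverses of $\Phi$ with disjoint images. Let $a_1(y)\geq a_2(y)$ be the two largest entries in the list of values of $(\frac14-F)_+$ on $\Phi^{-1}(y)$, padded with zeros. These functions are locally Lipschitz, and almost everywhere their gradients vanish or agree with the gradient of one branch. By the area formula, $\int|Da_k|^2\leq C\int_{M_F}|\nabla F|^2$.

Put $q=\frac14-a_1+a_2$. Near infinity $a_2=0$ and $a_1\to\frac14$. Where $q<\frac14$ we have $a_1>a_2$, so $a_1(y)$ is attained at a unique point $\Psi(y)$. Locally $\Psi$ is one of the smooth inverses, and $F\circ\Psi=\frac14-a_1\leq q$. The last claim holds because $\Psi$ is open and $\Phi\circ\Psi=\mathrm{id}$.
\end{proof}

A standard covering argument from potential theory shows that, up to negligible area, the set $\{q\geq\eps\}$ is concentrated near a few points.

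\begin{lemma}\label{lem-cover}
The set $\{q\geq\eps\}$ is covered by finitely many open balls $B_{r_j}(y_j)$ with $\sum r_j^{n-3/2}\leq C\eps^{-6}\ell^{n-3/2}$. Call a ball \emph{large} if $r_j>\eps^{14}\ell$ and \emph{small} otherwise. Then all $r_j\lesssim\ell$, the number of large balls is $k_0\lesssim1$, and
\[
\sum_{\rm small}r_j^{n-1}\leq C\eps\,\ell^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $\rho_k=2^k\eps^{-4}\ell$ for $k\in\mathbb Z$, and suppose $q(y)\geq\eps$. Telescoping the averages of $q$ over the balls $B_{\rho_k}(y)$ and using the Poincar\'e inequality,
\[
\eps\leq C\sum_{k\in\mathbb Z}e_k^{1/2},\qquad e_k:=\rho_k^{2-n}\int_{B_{\rho_k}(y)}|Dq|^2.
\]
The terms with $k>0$ contribute at most $C(\ell/\rho_0)^{(n-2)/2}\leq C\eps^2$. Hence $e_k\geq2^{k/2}\eps^4$ for some $k\leq0$. For this $k$,
\[
\rho_k^{n-3/2}\leq\eps^{-6}\ell^{1/2}\int_{B_{\rho_k}(y)}|Dq|^2.
\]
By compactness and Vitali's lemma, the triples of finitely many disjoint such balls cover $\{q\geq\eps\}$. Summing gives the first bound, and the others follow from it.
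\end{proof}

Let $J_0$ be the union of these balls and $G_0=\Psi(\R^n\setminus J_0)$. Then $|\pr G_0|\lesssim\ell^{n-1}$ and $\Leb(J_0)\lesssim\ell^n$. The next lemma removes the wells, and it determines the constant $\Lambda_n$.

\begin{lemma}\label{lem-wells}
There is a smooth closed domain $N\subset\inte M$ on which $\Phi$ is defined, equal to the union of a compact set and a neighborhood of infinity in the distinguished end, such that
\[
|\pr N|\leq(\Lambda_n+o(1))A(m),\qquad\int_{N\setminus G_0}(1+|d\Phi|)\lesssim\ell^{\,n-2/3}.
\]
Here $\Lambda_n$ depends only on $n$, and $\Lambda_3=1$.
\end{lemma}

\begin{proof}
Let $n\geq4$, and let $\tilde q$ be a mollification of $q$ with $|\tilde q-q|<\frac1{16}$. The Sobolev inequality gives $\Leb(\{\tilde q>\frac1{16}\})\leq C\ell^n$, and so
\[
\int_{1/16}^{1/8}|\{\tilde q=t\}|\,dt\leq C(m\ell^n)^{1/2}=C\ell^{n-1}.
\]
Take $N=\Psi(\{\tilde q\leq t\})$ for a suitable regular value $t\in(\frac1{16},\frac18)$. The required integral is at most $C\Leb(J_0)\lesssim\ell^n$.

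Now let $n=3$, so that $\ell=m$, and put $\lambda=m^{-2/3}$. Fill the boundary spheres of $M_{\rm ext}$ with balls, which we call caps, and extend the metric smoothly to obtain a manifold $M'$. Below, $\phi$ denotes a compactly supported Lipschitz function on $M'$.

\smallskip\noindent\emph{Step 1: a trace inequality on a minimizing hull.}
Let $B$ have least perimeter among bounded sets containing $M'\setminus G_0$. It exists because large coordinate spheres are mean convex, and $a:=P(B)\lesssim m^2$. Comparing $B$ with $B\cup\{|\phi|>t\}$ and integrating in $t$ gives
\begin{equation}\label{eq-hull}
\int_{\pr^*B}|\phi|\leq\int_{M'\setminus B}|\nabla\phi|.
\end{equation}
Since $M'\setminus B\subset G_0$, we can transport $\phi1_{M'\setminus B}$ to $\R^3$ by $\Phi$. The Euclidean $BV$ Sobolev inequality and \eqref{eq-hull} give $\|\phi\|_{3/2}\leq C\|\nabla\phi\|_1$, with norms taken over $M'\setminus B$. Applied to $\phi^4$, this gives $\|\phi\|_6\leq C\|\nabla\phi\|_2$. Then \eqref{eq-hull} applied to $\phi^4$ gives $\int_{\pr^*B}\phi^4\leq C\|\nabla\phi\|_2^4$. Therefore
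\begin{equation}\label{eq-traceB}
\int_{\pr^*B}\phi^2\leq Ca^{1/2}\int_{M'\setminus B}|\nabla\phi|^2.
\end{equation}

\smallskip\noindent\emph{Step 2: the $\mu$-bubble.}
Minimize $P(Z)-\lambda\vol(Z\cap B)$ among bounded sets $Z$ containing the caps. Submodularity of perimeter gives $P(Z\cap B)\leq P(Z)$ for every bounded $Z$, so there is a minimizer $Z\subset B$. It is outer-minimizing, since enlarging $Z$ cannot decrease $\vol(Z\cap B)$. Comparison with $B$ gives
\begin{equation}\label{eq-volZ}
P(Z)+\lambda\vol(B\setminus Z)\leq a.
\end{equation}
The surfaces parallel and close to $\pr M_{\rm ext}$ lie in $B$ and have mean curvature less than $\lambda$. They are barriers, so $Z$ contains a neighborhood of the caps. By the regularity theory for almost minimizers \cite[Part III]{Maggi}, $\pr Z$ is a $C^{1,\alpha}$ surface with weak mean curvature $|H|\leq\lambda$. It is thus of class $W^{2,p}$ for all $p<\infty$.

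Comparing $Z$ with $Z\cup(B\cap\{\phi^2>t\})$ and integrating in $t$, we find
\[
\int_{\pr Z}\phi^2+\lambda\int_{B\setminus Z}\phi^2\leq2\int_{B\setminus Z}|\phi||\nabla\phi|+\int_{\pr^*B}\phi^2.
\]
Multiply by $\lambda$. Use $2\lambda|\phi||\nabla\phi|\leq\frac34\lambda^2\phi^2+\frac43|\nabla\phi|^2$ in the first term on the right and \eqref{eq-traceB} in the second. Since $\lambda a^{1/2}\lesssim m^{1/3}$, we obtain
\begin{equation}\label{eq-key}
\lambda\int_{\pr Z}\phi^2+\frac{\lambda^2}4\int_{B\setminus Z}\phi^2\leq\frac43\int_{M'\setminus Z}|\nabla\phi|^2.
\end{equation}
Take $\phi=(|\nabla\Phi^j|^{1/2}-2)_+$ outside $Z$. By Theorem \ref{thm-3d}(ii) the right side is at most $Cm$. As $|\nabla\Phi^j|\leq2\phi^2+8$, this and \eqref{eq-volZ} yield
\begin{equation}\label{eq-dPhi}
\int_{B\setminus Z}(1+|d\Phi|)\leq C(a\lambda^{-1}+m\lambda^{-2})\lesssim m^{7/3}.
\end{equation}

\smallskip\noindent\emph{Step 3: smoothing.}
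Write $\pr Z$ as a graph over a nearby smooth surface and mollify the graph function at scale $\eta$. The mean curvature operator is quasilinear, and along $\pr Z$ its coefficients are $C^{0,\alpha}$. Its commutator with mollification is therefore $O(\eta^{\alpha-2/p})$ uniformly, which tends to $0$ if $p$ is large. This gives smooth surfaces with $H<2\lambda$ that are images of $\pr Z$ under diffeomorphisms arbitrarily $C^1$-close to the identity.

Let $N$ be the closed exterior of one of them. If it is close enough to $\pr Z$, then \eqref{eq-dPhi} gives the second claim of the lemma, $|\pr N|\lesssim m^2$, every surface enclosing $\pr N$ has area at least $(1-m)|\pr N|$, and
\begin{equation}\label{eq-traceN}
\lambda\int_{\pr N}\phi^2\leq\frac32\int_N|\nabla\phi|^2.
\end{equation}
In particular $N$ has no compact component. We may assume $\pr N\neq\emptyset$.

\smallskip\noindent\emph{Step 4: the area of $\pr N$.}
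By \eqref{eq-traceN}, the form $\mathcal Q(\phi,\zeta)=\int_N\langle\nabla\phi,\nabla\zeta\rangle-\frac\lambda2\int_{\pr N}\phi\zeta$ satisfies
\[
\mathcal Q(\phi,\phi)\geq\frac14\int_N|\nabla\phi|^2\geq\frac\lambda6\int_{\pr N}\phi^2.
\]
So in the completion of the test functions under the Dirichlet norm there is $\varphi$ with $\mathcal Q(\varphi,\zeta)=\frac\lambda2\int_{\pr N}\zeta$ for all $\zeta$. Testing with the negative part of $\varphi$ shows that $\varphi\geq0$. Testing with $\varphi$ gives $\int_{\pr N}\varphi^2\leq3\int_{\pr N}\varphi$, and hence $\int_{\pr N}\varphi\leq3|\pr N|$.

The function $w=1+\varphi\geq1$ is harmonic and tends to $1$ at infinity. It satisfies $\pr_\nu w=-\frac\lambda2w$ on $\pr N$, where $\nu$ points into $N$. Thus $w^4g$ has non-negative scalar curvature, and its mass is at most
\[
m+\frac1{2\pi}\int_{\pr N}\frac\lambda2w\leq m+\frac\lambda\pi|\pr N|=(1+o(1))m.
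\]
In this metric $\pr N$ has mean curvature $w^{-2}(H-2\lambda)<0$ with respect to $\nu$. Its least area enclosure is therefore a smooth outer-minimizing minimal surface in $\inte N$. Since $w\geq1$, the area of that surface is at least $(1-m)|\pr N|$. Theorem \ref{thm-3d}(iii) now gives $|\pr N|\leq(16\pi+o(1))m^2$.
\end{proof}

It remains to remove the shortcuts. We keep the part of $N\setminus G_0$ lying over a neighborhood of the large balls and discard the rest.

\begin{prop}\label{prop-O}
There are closed domains $G\subset O\subset N$ containing a neighborhood of infinity, and a Lipschitz function $\chi:M\to[0,1]$ equal to $1$ on $G$, with the following properties.
\begin{enumerate}[(a)]
\item On $\{\chi>0\}$ the map $\Phi$ is injective and $\sup|\Phi^*\delta-g|_g=o(1)$. The set $J=\R^n\setminus\Phi(G)$ is bounded, and $\pr J=\Phi(\pr G)$. Also $|\pr G|\lesssim\ell^{n-1}$ and $\int|\nabla\chi|^2\lesssim m$.
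\item $|\pr O|\leq(\Lambda_n+o(1))A(m)$ and $\int_{O\setminus G}(1+|d\Phi|)=o(\ell^{n-1})$.
\item For each unit vector $e$ there is a $1$-Lipschitz function $\psi_e:\R^n\to\R$ such that $\sup_y|\psi_e(y)-e\cdot y|=o(1)$ and $\psi_e\circ\Phi$ is $(1+o(1))$-Lipschitz along paths in $O$. The errors are uniform in $e$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $G=N\cap G_0$. Define $\chi\circ\Psi=\min\{1,(2-q/\eps)_+\}$, and $\chi=0$ off the image of $\Psi$. Then (a) follows from the preceding lemmas.

Let $\sigma=\eps/(k_0+1)$, so that $\sigma^{-1}\lesssim1$. By the coarea formula and Lemma \ref{lem-wells}, for each large ball there is $t_j\in(\sigma,2\sigma)$ with
\[
\big|\{|\Phi-y_j|=t_j\}\cap(N\setminus G_0)\big|\lesssim\ell^{\,n-2/3}.
\]
Let $Y$ be the union of the closed balls $\overline B_{t_j}(y_j)$. Its interior contains the closures of the large balls, because $r_j\lesssim\ell$. Set
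\[
O=N\cap\big(G_0\cup\Phi^{-1}(Y)\big).
\]
Then $\pr O$ is covered by $\pr N$, the part of $\pr G_0$ that comes from small balls, and the $k_0$ hypersurfaces just chosen. The last two contributions have area $o(\ell^{n-1})$. Since $O\setminus G\subset N\setminus G_0$, this proves (b).

The set $I=\{e\cdot y:y\in Y\}$ has length at most $4\eps$. Let $\psi_e(y)=\int_0^{e\cdot y}1_{\R\setminus I}$. Along a path in $O$, the derivative of $\psi_e\circ\Phi$ vanishes at almost every time at which $\Phi\in Y$. At all other times the path is in $G$, where (a) applies. This proves (c).
\end{proof}

Properties (a)--(c) survive a change of metric by a factor $1+o(1)$, and composition of $\Phi$ with a rigid motion. By \eqref{eq-approx} with $\eta=m^2$, Proposition \ref{prop-O} therefore holds for the manifolds of Theorem \ref{thm-AF}. It also holds for Shi--Tam extensions, with $m=\mBY(\Sg)$.

\section{Proof of the main result}\label{Sproof}

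We first recall the criteria for convergence that we use. An \emph{$\eta$-isometry} is a map that changes distances by at most $\eta$ and has $\eta$-dense image. Compact spaces converge in the measured Gromov--Hausdorff sense if there are Borel $o(1)$-isometries to the limit under which the measures converge weakly. For the intrinsic flat distance \cite{SW}, we use the following consequence of an estimate of Lakzian and Sormani.

\begin{thm}[{\cite[Theorem 4.6]{LS}}]\label{thm-LS}
Let $E_i$ be precompact oriented Riemannian manifolds of bounded diameter. Let $V_i\subset E_i$ be subregions with $|\pr V_i|$ bounded, and $\Theta_i:V_i\to U$ orientation preserving embeddings. Suppose that
\[
\sup_{V_i}|\Theta_i^*\delta-g_i|_{g_i},\quad\sup_{x,y\in V_i}\big|d_{E_i}(x,y)-|\Theta_i(x)-\Theta_i(y)|\big|,
\]
$\vol(E_i\setminus V_i)$ and $\Leb(U\setminus\Theta_i(V_i))$ all tend to $0$. Then $E_i\to\overline U$ in the intrinsic flat sense.
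\end{thm}

We also need an isoperimetric argument of a familiar type.

\begin{lemma}\label{lem-ode}
Let $Q'$ be $\R^n$ or a bounded connected Lipschitz open set in $\R^n$, and let $s,K>0$. There are $c,C>0$ such that the following holds. Let $h$ be locally $K$-Lipschitz on an open subset of $Q'$, with $\Leb(\{h>s\})\leq c$. Let $S$ be a set such that $Q'\cap\pr\{h>t\}\subset\{h=t\}\cup S$ for all $t>s$. Then
\[
\Leb(\{h>2s\})\leq C|S|^{\frac n{n-1}}.
\]
\end{lemma}

\begin{proof}
Let $v(t)=\Leb(\{h>t\})$. For small $c$, the relative isoperimetric inequality and the coarea formula give $c_1v^{\frac{n-1}n}\leq-Kv'+|S|$ for almost every $t>s$, with $c_1=c_1(Q')$. If $c_1v(2s)^{\frac{n-1}n}>2|S|$, then $(v^{1/n})'\leq-c_1/(2nK)$ almost everywhere on $(s,2s)$. Since $v$ is non-increasing, this forces $v(s)^{1/n}\geq c_1s/(2nK)$, which is false if $c$ is small.
\end{proof}

Now let $(\Omega,g)$ run through a sequence in $\mathcal F_U$ with $0<m=\mBY(\Sg)\to0$, and apply Proposition \ref{prop-O} to the Shi--Tam extension $M=\Omega\cup X$. Constants may depend on $U$. Each ray $\pi^{-1}(p)$ eventually lies in $\inte G$. It thus lies entirely in $\inte G$ unless $p$ belongs to
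\begin{equation}\label{eq-beta}
\beta:=\pi(X\cap\pr G),\qquad\text{where}\quad|\beta|\leq|\pr G|\lesssim\ell^{n-1}.
\end{equation}
In particular $\Leb(Q\setminus G)\lesssim\ell^{n-1}$. On $Q$ we have $dV_g=u\,dx$ and $|D\chi|\leq\max\{1,u\}|\nabla\chi|$. By Lemma \ref{lem-u},
\[
\int_Q|D\chi|\,dx\leq\Big(\int_Q|\nabla\chi|^2\,dV_g\Big)^{1/2}\Big(\int_{Q\setminus G}(u+u^{-1})\,dx\Big)^{1/2}\lesssim m.
\]
So for some $t\in(0,1)$ the open set $G'=Q\cap\{\chi>t\}$, which contains $Q\cap G$, satisfies
\begin{equation}\label{eq-Gprime}
|Q\cap\pr G'|\lesssim m\quad\text{in the Euclidean metric.}
\end{equation}

\begin{lemma}\label{lem-rigid}
After composition with rigid motions, $\Phi|_{G'}$ converges to the identity in Lebesgue measure on $Q$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. On $G'$ we have $|\pr_e\Phi|\leq(1+o(1))\max\{1,u\}$ for unit vectors $e$, and $|\det D\Phi|=(1+o(1))u$. Recall that $u\to1$ in $L^1(Q)$.

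Translate so that each component of $\Phi|_{G'}$ has median $0$. Truncate the components at $\pm m^{-1/2}$ and extend them by $0$ to $Q$. By \eqref{eq-Gprime}, the jump part of the derivative of the resulting map has mass $\lesssim m^{1/2}$. By the Poincar\'e inequality these maps are bounded in $BV(Q)$. A subsequence converges in $L^1$ to a map $\Phi_\infty$ with $|\pr_e\Phi_\infty|\leq1$ for all $e$. So $\Phi_\infty$ is locally $1$-Lipschitz, and $\Phi\to\Phi_\infty$ in measure.

Let $K\subset Q$ be compact. Outside a set of measure $o(1)$, $\Phi$ maps $K$ injectively into any given neighborhood of $\Phi_\infty(K)$, with Jacobian tending to $1$ in $L^1$. Hence $\Leb(\Phi_\infty(K))\geq\Leb(K)$. Apply this to $K=\overline B_t(x)\cup\overline B_t(x')$, where $t=|x-x'|$ is small. Its image lies in $\overline B_t(\Phi_\infty(x))\cup\overline B_t(\Phi_\infty(x'))$, which has smaller volume than $K$ if $|\Phi_\infty(x)-\Phi_\infty(x')|<t$. So $\Phi_\infty$ is a local isometry, and since $Q$ is connected it is a rigid motion.
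\end{proof}

We keep this normalization, and put $\Omega^*=\Phi(\inte(\Omega\cap G))$, a bounded open set in $\R^n$. From now on $\Phi^{-1}$ denotes the inverse of $\Phi|_G$, and $U_t$ is the open $t$-neighborhood of $U$.

\begin{lemma}\label{lem-bdry}
There are $\eta=o(1)$ and a closed set $\Sg^*\subset\Sg$ containing $\beta$, with $|\Sg^*|\to0$, such that $|\Phi(p)-p|<\eta$ on $\Sg\setminus\Sg^*$. The set $S=\pr J\cup\Phi(\Sg^*\cap G)$ satisfies
\begin{equation}\label{eq-S}
\pr\Omega^*\subset S\cup\Phi(\Sg\setminus\Sg^*),\qquad|S|^{\frac n{n-1}}=o(\ell^{n-1}).
\end{equation}
Moreover $\Leb(\Omega^*\triangle U)\to0$.
\end{lemma}

\begin{proof}
Fix $\rho\in(0,1)$ and let $Q'=\{\rho<r<2\}$. By Lemma \ref{lem-u}, $h=|\Phi-\mathrm{id}|$ is locally $C_\rho$-Lipschitz on $G'\cap Q'$. Lemmas \ref{lem-ode} and \ref{lem-rigid} give
\[
\Leb(\{h>\rho\})\leq C_\rho|Q\cap\pr G'|^{\frac n{n-1}}.
\]
If $p\notin\beta$ and $h(p,r)\leq\rho$ for some $r\in(\rho,2\rho)$, then integrating along the ray gives
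\[
|\Phi(p)-p|\leq3\rho+2\int_0^{2\rho}u(p,r)\,dr<C\sqrt\rho.
\]
The remaining points $p\notin\beta$ form a set of area at most $\rho^{-1}\Leb(\{h>\rho\})$. Now let $\rho\to0$ sufficiently slowly along the sequence, in particular so that $C_\rho/\rho\leq\eps^{-1}$. Put $\eta=C\sqrt\rho$ and $\Sg^*=\beta\cup\{p\notin\beta:|\Phi(p)-p|\geq\eta\}$. By \eqref{eq-beta} and \eqref{eq-Gprime}, $|\Sg^*|+|S|\lesssim m^{\frac n{n-1}}$. This gives \eqref{eq-S}, because $(n-2)n^2>(n-1)^3$ for $n\geq3$.

Every outward normal ray from a point of $\Omega^*\cap\pr U_\eta$ meets $S$. Since projection onto $\overline U_\eta$ is $1$-Lipschitz, $\Omega^*\setminus\overline U_\eta$ has perimeter at most $2|S|$. Hence $\Leb(\Omega^*\setminus U)\to0$.

For the other inclusion, let $\theta=1$ on $\Omega$ and $\theta=\min\{1,(2-r)_+\}$ on $X$. Let $\vartheta=\theta\circ\Phi^{-1}$, extended by $0$ on $J$. Since $|\nabla r|\,dV_g=dx$, Lemma \ref{lem-rigid} gives
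\[
\int_{U_1}|D\vartheta|\leq2\Leb\big(\{x\in G:1<r<2,\ \Phi(x)\in U_1\}\big)+|\pr J|\to0.
\]
Also $\vartheta=1$ on $\Phi(G\cap\{0<r<1\})$, which meets $U_1$ in a set of measure bounded below. By the Poincar\'e inequality, $\vartheta\to1$ in $L^1(U_1)$. So $\Phi(G\cap(\Omega\cup Q))$ covers $U$ up to measure $o(1)$. Finally $\Leb(U\cap\Phi(G\cap Q))\to0$, by Lemma \ref{lem-rigid} and the $L^1$ convergence of the Jacobian. Thus $\Leb(U\setminus\Omega^*)\to0$.
\end{proof}

In the next two lemmas $s>0$ is small and fixed. The constants $C$ do not depend on $s$, but the terms $o(\cdot)$ may.

\begin{lemma}\label{lem-cut}
There is a closed domain $E'\subset O\cap\Omega$ containing $\Sg\setminus\Sg^*$ such that
\begin{enumerate}[(i)]
\item $|\pr E'\setminus\Sg|\leq|\pr O|+o(\ell^{n-1})$ and $\vol((O\cap\Omega)\setminus E')\to0$,
\item $\Phi(E')$ is within Hausdorff distance $Cs$ of $U$, and
\item $d_\Omega(z,z')\leq|\Phi(z)-\Phi(z')|+Cs$ for all $z,z'\in E'$ with $|\Phi(z)-\Phi(z')|\leq1$.
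\end{enumerate}
\end{lemma}

\begin{proof}
Say that $y$ \emph{sees} $y'$ if the segment $[y,y']$ misses $S$. Let $b(y)$ be the measure of the set of points of $B_2(y)$ that $y$ does not see. For a fixed vector $v$, the set of $y$ for which $[y,y+v]$ meets $S$ has measure at most $|v||S|$. So $\int_{\R^n}b\leq C|S|\to0$.

Fix a family of disjoint congruent closed balls in $U$ such that $B_s(y)$ contains one of them for every $y\in\overline U$. Since $\Leb(U\setminus\Omega^*)\to0$, we can choose a point $w_k\in\Omega^*$ in the $k$th ball so that $\sum_kb(w_k)\to0$. Put $x_k=\Phi^{-1}(w_k)$.

By \eqref{eq-S}, a segment from $w_k$ that misses $S$ can first leave $\Omega^*$ only at a point of $\Phi(\Sg\setminus\Sg^*)$, and such a point is within $\eta$ of $\pr U$. Up to that point, the segment lifts to a path in $\Omega$ that is at most $1+o(1)$ times as long. If $|w_k-w_l|\leq\frac32$, some point of the $l$th ball is seen by both $w_k$ and $w_l$. Since $U$ is convex, it follows that
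\begin{equation}\label{eq-net}
d_\Omega(x_k,x_l)\leq|w_k-w_l|+5s.
\end{equation}
On $O\cap\Omega$ define
\[
h(x)=\min_k\big(d_\Omega(x,x_k)+|\Phi(x)-w_k|\big),\qquad\text{so that}\quad|\nabla h|\leq1+|d\Phi|.
\]
The same lifting shows that $h\circ\Phi^{-1}\leq3s$ on $\Omega^*$ outside a set of measure $o(1)$.

We claim that $h\leq C_0s$ on $\Sg\setminus\Sg^*$, for some $C_0=C_0(U)\geq3$. Given $p\in\Sg\setminus\Sg^*$, choose $w_k\in B_s(p)$. At least half of $B_s(p)$ lies outside $U$, so $w_k$ sees a point of $B_s(p)\setminus\Omega^*$. The segment to that point first leaves $\Omega^*$ at some $\Phi(p')\in B_s(p)$ with $p'\in\Sg\setminus\Sg^*$. Then $|p-p'|\leq s+\eta$, and so $d_\Omega(p,x_k)\leq d_\Sg(p,p')+3s\leq Cs$. Also $|\Phi(p)-w_k|\leq s+\eta$, and the claim follows.

We can thus apply Lemma \ref{lem-ode} in $\R^n$ to $h\circ\Phi^{-1}$ on $\Omega^*$. Together with \eqref{eq-S} and Proposition \ref{prop-O}(b), it gives
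\[
\int_{\{h>2C_0s\}}(1+|\nabla h|)\,dV_g=o(\ell^{n-1}).
\]
Approximate $h$ uniformly and in $W^{1,1}$ by a smooth function $\tilde h$. By the coarea formula, some generic level $\{\tilde h=t\}$ with $t\in(3C_0s,4C_0s)$ has area $o(\ell^{n-1})$. Then $E'=\{\tilde h\leq t\}$ satisfies (i), and contains $\Sg\setminus\Sg^*$ and all the $x_k$. Since $h\leq5C_0s$ on $E'$, (ii) follows, and (iii) follows from \eqref{eq-net}.
\end{proof}

The paths provided by (iii) may leave $E'$. We restore finitely many of them as thin tubes, separated from $E'$ except at their ends so that they create no new shortcuts.

\begin{lemma}\label{lem-wires}
There are a connected closed domain $E\subset\Omega$ and a closed domain $E''\subset E\cap E'$ containing $E'\cap\Sg$ such that
\[
\vol(E\setminus E'')+\vol(E'\setminus E'')+|(\pr E\cup\pr E'')\setminus\pr E'|\leq\ell^n,
\]
every point of $E$ is within $d_E$-distance $C\sqrt s$ of $E''$, and for $x,y\in E''$,
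\begin{equation}\label{eq-dist}
\big|d_E(x,y)-|\Phi(x)-\Phi(y)|\big|\leq C\sqrt s\,\big(1+|\Phi(x)-\Phi(y)|\big).
\end{equation}
\end{lemma}

\begin{proof}
Choose finitely many points $z_j\in\inte E'$ such that each $x\in E'$ satisfies $d_{E'}(x,z_j)+|\Phi(x)-\Phi(z_j)|<s$ for some $j$. For each pair with $l_{jk}:=|\Phi(z_j)-\Phi(z_k)|\leq2\sqrt s$, join $z_j$ to $z_k$ by a smooth arc in $\inte\Omega$ whose length lies in $(l_{jk},l_{jk}+Cs)$. This is possible by Lemma \ref{lem-cut}(iii), since an arc that is too short can be lengthened. As $n\geq3$, we may take the arcs embedded, geodesic near their endpoints, and transverse to $\pr E'$ at smooth points of it. We may also assume that their interiors avoid each other and all the $z_j$.

Choose small disjoint closed convex balls $B_j\subset\inte E'$ centered at the $z_j$, which meet the arcs only in radial segments. Take them so small that the part of the arc from $z_j$ to $z_k$ outside them is longer than $\max\{|\Phi(x)-\Phi(y)|:x\in B_j,\ y\in B_k\}$. Let $T_\rho$ be the open $\rho$-neighborhood of the arcs with the balls $B_j$ removed, and put
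\[
E''=E'\setminus T_{2\rho},\qquad E=E''\cup\overline{T_\rho}.
\]
For small $\rho$, the set $\overline{T_\rho}$ consists of disjoint tubes, each meeting $E''$ only on its two balls. As $\rho\to0$, the volumes and areas in the statement tend to $0$. The arcs have codimension at least two and are transverse to $\pr E'$, so distances in $E''$ exceed those in $E'$ by an amount that tends uniformly to $0$. Also, the least length of a path through a tube tends to the length of its axis. Fix $\rho$ small accordingly.

For the upper bound in \eqref{eq-dist}, divide $[\Phi(x),\Phi(y)]$ into at most $1+|\Phi(x)-\Phi(y)|/\sqrt s$ pieces of length at most $\sqrt s$. By Lemma \ref{lem-cut}(ii) and the convexity of $U$, each division point is within $Cs$ of some $\Phi(z_j)$. At the two ends, choose $z_j$ within $d_{E''}$-distance $2s$ of $x$ and $y$. Consecutive points $z_j$ are equal or joined by an arc, and each step loses at most $Cs$.

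For the lower bound, take a path in $E$ from $x$ to $y$. An excursion into a tube that returns to the same ball can be replaced by a geodesic in that ball without increasing the length. On a passage through a tube, the change of $\psi_e\circ\Phi$ is at most the length of the passage, by the choice of the balls. On the rest of the path Proposition \ref{prop-O}(c) applies. Taking $e$ parallel to $\Phi(x)-\Phi(y)$ gives $|\Phi(x)-\Phi(y)|\leq(1+o(1))d_E(x,y)+o(1)$.
\end{proof}

We can now give the precise form of Theorem \ref{thm-main}.

\begin{thm}\label{thm-main2}
Let $n\geq3$ and let $(\Omega_i,g_i)\in\mathcal F_U$ satisfy $0<m_i=\mBY(\Sg_i)\to0$. There are connected compact domains $E_i\subset\Omega_i$ satisfying \eqref{eq-main}, numbers $\eta_i\to0$, and Borel $\eta_i$-isometries $\Theta_i:(E_i,d_{E_i})\to\overline U$ with the following properties.
\begin{enumerate}
\item On an open set $V_i\subset E_i$, the map $\Theta_i$ is a smooth embedding with $|\Theta_i^*\delta-g_i|_{g_i}\leq\eta_i$, and $\vol(E_i\setminus V_i)+\Leb(U\setminus\Theta_i(V_i))\leq\eta_i$.
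\item Every $p\in\Sg_i$ outside a set of area at most $\eta_i$ lies in $E_i$ and satisfies $|\Theta_i(p)-p|\leq\eta_i$.
\end{enumerate}
The spaces $E_i$ converge to $\overline U$ in the measured Gromov--Hausdorff sense and, when suitably oriented, in the intrinsic flat sense. Moreover $\vol(E_i)\to\vol(U)$.
\end{thm}

\begin{proof}
Apply Lemmas \ref{lem-cut} and \ref{lem-wires}, with $s\to0$ so slowly along the sequence that all their error estimates remain valid. Then \eqref{eq-main} follows from Proposition \ref{prop-O}(b). On $E''$, let $\Theta$ be $\Phi$ followed by the nearest point projection onto $\overline U$. On the rest of each tube, let $\Theta$ equal its value at an endpoint of the corresponding arc. By \eqref{eq-dist} and Lemma \ref{lem-cut}(ii), $\Theta$ is a $C\sqrt s$-isometry. Property (2) follows from Lemma \ref{lem-bdry}.

Let $G_1$ be the unbounded component of $G$. By the isoperimetric inequality applied to their images, the other components have total volume $o(1)$. Orient $M$ so that $\Phi|_{G_1}$ preserves orientation. Let $V$ be the interior of $E''\cap G_1\cap\Phi^{-1}(U')$, where $U'\Subset U$ is a generic homothetic copy of $U$ with $\Leb(U\setminus U')\leq m$. Then $\Theta=\Phi$ on $V$, and $|\pr V|$ is bounded. Property (1) follows from Proposition \ref{prop-O} and the volume statements in Lemmas \ref{lem-bdry}--\ref{lem-wires}. It implies that $\Theta$ pushes the volume measures forward to measures converging to $\Leb|_U$ in total variation. Intrinsic flat convergence follows from Theorem \ref{thm-LS}.
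\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-AF}]
Apply Proposition \ref{prop-O}, and set $\Omega=M$, $U=\R^n$, $\Sg=\emptyset$, $S=\pr J$ and $\Omega^*=\R^n\setminus\overline J$. The conclusions of Lemma \ref{lem-bdry} then follow from $|\pr J|\lesssim\ell^{n-1}$ and the isoperimetric inequality. The proof of Lemma \ref{lem-cut} applies with the balls centered on a lattice. The function $b$ vanishes far from $J$, so $\{h>3s\}$ is relatively compact, and $h$ needs to be smoothed only on a compact set.

Choose a ball $B\subset\R^n$ containing the $2$-neighborhood of $J\cup\Phi(O\setminus G)\cup\Phi(O\setminus E')$. In Lemma \ref{lem-wires}, choose points $z_j$ only for the compact set $\{x\in E':\Phi(x)\in\overline B\}$. The parts of a segment outside $B$ lift directly to $E'$, so the proof of \eqref{eq-dist} goes through. Let $s\to0$ slowly and define $\Theta$ as before. It is then an almost isometry on balls of any fixed radius, uniformly in their centers. Off sets of volume $o(1)$ in $E$ and in $\R^n$, it is a diffeomorphism with distortion $o(1)$. This gives the convergence for all base points, and the area bound follows as before.
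\end{proof}

\begin{remark}\label{rem-sharp}
No constant smaller than $1$ is possible in \eqref{eq-main}. Let $U$ be the unit ball and let $\varrho_0\to0$. Consider $dt^2+\varrho(t)^2g_{\mathbb S^{n-1}}$ for $-L\leq t\leq t_1$, where
\[
\varrho=\varrho_0\ \text{ for }t\leq0,\qquad2\varrho\varrho''=(n-2)\zeta(t)(1-\varrho'^2),\qquad\varrho(t_1)=1,
\]
and $\zeta$ increases smoothly from $0$ on $t\leq0$ to $1$ on $t\geq\varrho_0^2$. This is a Schwarzschild region with a cylinder attached, and it belongs to $\mathcal F_U$. For $t\geq\varrho_0^2$ the quantity $\varrho^{n-2}(1-\varrho'^2)$ is a constant, equal to $(1+o(1))\varrho_0^{n-2}$. So $m=1-\varrho'(t_1)$ satisfies $A(m)=(1+o(1))\omega_{n-1}\varrho_0^{n-1}$.

Choose $L$ with $L\varrho_0^{n-1}\to\infty$, and let $E$ be any domain with bounded volume and $|\Sg\setminus E|\to0$. Only a fraction $o(1)$ of the radial lines lie entirely in $E$, and only a fraction $o(1)$ meet $\Sg$ outside $E$. All the others meet $\pr E\setminus\Sg$. Since $\varrho\geq\varrho_0$, we get $|\pr E\setminus\Sg|\geq(1-o(1))A(m)$.
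\end{remark}

\section{Graphical manifolds}\label{Sgraphs}

In this section $U\subset\R^n$, $n\geq3$, is any smooth bounded domain with connected boundary. The flat distance $d_F(T_1,T_2)$ is the infimum of $\mathbf M(T)+\mathbf M(T')$ over integral currents in $\overline U\times\R$ with $T_1-T_2=T+\pr T'$.

\begin{definition}\label{def-graphs}
Let $U_o\Subset U$ be a smooth open set, possibly empty, with $\overline U\setminus U_o$ connected. Let $f:\overline U\setminus U_o\to\R$ be continuous and smooth away from $\pr U_o$, and suppose its graph is a smooth hypersurface with boundary. Put $W=(1+|Df|^2)^{1/2}$ and $p=Df/W$. We write $f\in\mathcal G_U$ if
\begin{enumerate}[(i)]
\item $f=0$ on $\pr U$, $f$ is locally constant on $\pr U_o$, and $|Df|\to\infty$ at $\pr U_o$, and
\item the graph has scalar curvature $R\geq0$ and mean curvature $\widehat H=\dv p\geq0$.
\end{enumerate}
\end{definition}

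Where $Df\neq0$, let $\nu=Df/|Df|$, let $\FH=\dv\nu$ be the Euclidean mean curvature of the level set, and let $\kappa=\pr_\nu|p|$. Then $\kappa$ is a diagonal entry of the second fundamental form of the graph, so the Gauss equation and $R\geq0$ give
\begin{equation}\label{eq-kappa}
\widehat H=\kappa+|p|\FH,\qquad|\kappa|\leq|\widehat H|.
\end{equation}
Thus $\widehat H\geq0$ wherever $\FH>0$. By continuity, the condition $\widehat H\geq0$ holds if almost every level set is strictly mean convex, as is assumed in \cite{ACM}.

\begin{proof}[Proof of Theorem \ref{thm-graphs}]
We may assume that $f$ is not constant. By \eqref{eq-kappa}, $0\leq|p|\FH\leq2\widehat H$. For $\tau>0$ we therefore have three vector fields with non-negative divergence, the first of which is Lam's \cite{Lam}:
\begin{gather*}
\dv(\widehat Hp-D_pp)=R,\qquad\dv(|p|p)=|p|(2\widehat H-|p|\FH),\\
\dv\frac p{(|p|^2+\tau^2)^{1/2}}=\frac{\tau^2\widehat H+|p|^3\FH}{(|p|^2+\tau^2)^{3/2}}.
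\end{gather*}
Terms containing $\FH$ are read as $0$ where $p=0$. The $\nu$-components of the three fields are $|p|^2\FH$, $|p|^2$ and $|p|(|p|^2+\tau^2)^{-1/2}$, all non-negative.

The level sets near a component of $\pr U_o$ are closed hypersurfaces surrounding it. Since $\FH\geq0$, their normal $\nu$ points away from $U_o$. The maximum principle and Hopf's lemma then show that $f<0$ off $\pr U$ and that $0$ is a regular value. The mean curvature of $\pr U$ in the graph is $\FH/W$, and $1-W^{-1}\geq|p|^2/2$. Hence, as in \cite{Lam,ACM},
\[
\int_{\pr U}|p|^2\FH\leq c_nm,\qquad c_n=2(n-1)\omega_{n-1}.
\]
In particular $m>0$. As before, put $\ell=m^{1/(n-2)}$.

Let $\Sg_h=\{f=h\}$ and $\V(h)=|\Sg_h|$. Apply the divergence theorem between regular levels, after removing thin collars of $\pr U_o$ bounded by level sets. The fluxes out of these collars are non-negative. Letting $\tau\to0$ in the third field, we find that $\V$ is non-decreasing off a null set, that $\V\leq|\pr U|$, and that for almost every $h\in(-L,0)$,
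\begin{equation}\label{eq-mono}
\int_{\Sg_h}|p|^2\FH\leq c_nm,\qquad\int_{\Sg_h}|p|^2\leq\int_{\pr U}|p|^2,\qquad\V'(h)\geq\int_{\Sg_h}\frac\FH{|Df|}.
\end{equation}
In the same way $\int_{\pr U_o}\FH\leq c_nm$. The Michael--Simon inequality \cite{MS} gives $\int_S|\FH|\geq c|S|^{\frac{n-2}{n-1}}$ for every closed hypersurface $S\subset\R^n$. With the isoperimetric inequality, this yields $\Leb(U_o)\leq C\ell^n$.

We now adapt the differential inequality of Huang and Lee \cite{HL}. Let $I(h)=\int_{\Sg_h}\FH$. Call $h$ \emph{low} if $I(h)<4c_nm$, and \emph{high} otherwise. At low levels $\V\leq C\ell^{n-1}$. At a high level put $\alpha^2=4c_nm/I\leq1$. Where $|Df|>\alpha$ we have $|p|^2\geq\alpha^2/2$, so by \eqref{eq-mono} this part of $\Sg_h$ contributes at most $I/2$ to $I$. Therefore
\[
\V'\geq\frac I{2\alpha}\geq c\,m^{-1/2}\,\V^\gamma,\qquad\gamma=\frac{3(n-2)}{2(n-1)}<\frac32.
\]
For each fixed $b\geq\frac12$ it follows that
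\begin{equation}\label{eq-high}
\int_{\rm high}\V^b\,dh\leq Cm^{1/2}\int_0^{|\pr U|}t^{b-\gamma}\,dt\leq Cm^{1/2}.
\end{equation}

Extend $f$ continuously by constants over $U_o$. Using the region between the extended graph and $\overline U\times\{0\}$, the isoperimetric inequality and \eqref{eq-high}, we obtain
\[
d_F\leq\Leb(U_o)+\int_U|f|\leq C\ell^n+C\int_{-L}^0\V^{\frac n{n-1}}\,dh\leq C\big(\ell^n+m^{1/2}+L\ell^n\big).
\]
Since $m\leq C(U)$, we have $\ell^n\leq Cm\leq Cm^{1/2}$, and the first estimate follows. Next, $0\leq W-1\leq|p||Df|$, so the coarea formula gives
\[
\big|\vol(\graph[f])-\vol(U)\big|\leq\Leb(U_o)+\int_{-L}^0\int_{\Sg_h}|p|\;dh.
\]
The inner integral is at most $\V$. So the low levels contribute at most $CL\ell^{n-1}$, and the high levels at most $Cm^{1/2}$. If $\pr U$ is strictly mean convex, then $\int_{\pr U}|p|^2\leq Cm$, and \eqref{eq-mono} also bounds the inner integral by $C(m\V)^{1/2}$. By \eqref{eq-high} with $b=\frac12$, the high levels then contribute at most $Cm$.
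\end{proof}

\begin{remark}
These rates are attained over the unit ball. A radial, non-decreasing $f$ with $|p|^2=2\mu(|x|)|x|^{2-n}<1$ has $R\geq0$ and $\widehat H\geq0$ whenever $\mu$ is non-decreasing. For small $\varrho_0$, take $\mu=0$ for $|x|\leq\varrho_0/4$ and $2\mu=\varrho_0^{n-2}$ for $|x|\geq2\varrho_0$. Then $\ell$ is comparable to $\varrho_0$, and $L$ can be made arbitrarily large by taking $|p|$ close to $1$ on $\varrho_0/2\leq|x|\leq\varrho_0$. Testing the currents against the vector field $(x,0)/n$ gives
\[
d_F\geq\int_U|f|\geq c\big(m^{1/2}+L\ell^n\big).
\]
The excess volume $\int_U(W-1)$ is at least $cm$, and it is at least $cL\ell^{n-1}$ when $L\geq1$. In particular, the condition $L\ell^n\to0$ in case (1) of \cite[Theorem 4.1]{ACM} gives flat convergence, but convergence of the volumes in general requires the stronger condition $L\ell^{n-1}\to0$.
\end{remark}

\end{document}
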